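\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calC}{\mathcal{C}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Diag}{Diag}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Eigenvalue estimates for normal operators in factors]{Eigenvalue estimates for normal operators in factors with applications to derivations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For normal $n\times n$ matrices $a,b$ we show:

The eigenvalues of $a$ can be paired with those of $b$ so that the distances $d_1\geq\dots\geq d_n$ within the pairs satisfy
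$$d_k\leq \frac{C}{k}\sum_{j=1}^k s_j(a-b),\qquad 1\leq k\leq n,$$
where $s_j$ are the singular values and $C$ is an absolute constant.

This bound is optimal up to the value of $C$. It yields a Hoffman--Wielandt inequality in every Schatten norm with $1<p\leq\infty$, with a constant independent of $n$. The same estimate holds in II$_1$-factors and for compact perturbations of normal operators on a Hilbert space. Furthermore, for normal $a,b$ in a finite factor $\calM$ and $1\leq p\leq2$, we compute exactly the norm of the map $x\mapsto ax-xb$ from $\calM$ to $L_p(\calM,\tau)$.
\end{abstract}
\maketitle

\section{Introduction}
Two elements $a,b$ of a von Neumann algebra $\calM$ define the generalized derivation $\delta_{a,b}(x)=ax-xb$, and $\delta_a=\delta_{a,a}$ is an inner derivation. On $B(H)$ one has Stampfli's formula $\|\delta_a\|=2\min_{z\in\CC}\|a-z\mathbf 1\|$ \cite{St}. Ber, Borst and Sukochev \cite{BBS} found that its $L_1$-analogue can fail in finite factors. For normal $a$ they proved the sharp bounds
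\begin{align}\label{eq:BBS}
\sqrt3\min_{z\in\CC}\|a-z\mathbf 1\|_1\leq\|\delta_a\|_{\calM\to L_1(\calM,\tau)}\leq2\min_{z\in\CC}\|a-z\mathbf 1\|_1 .
\end{align}
Their lower bound is obtained by testing $\delta_a$ on a unitary that rearranges the spectrum of $a$.

For a unitary $u$ we have $\|\delta_{a,b}(u)\|_p=\|a-ubu^*\|_p$. The supremum of this quantity over $u$ is the norm of $\delta_{a,b}$, and the infimum is the distance between the unitary orbits of $a$ and $b$. Our aim is to describe both extremes, for normal $a$ and $b$, through rearrangements of the spectra.

The infimum is the subject of the classical spectral variation problem, see \cite[Chapters VI and VII]{Bh}. Let $a,b$ be normal $n\times n$ matrices with eigenvalues $\alpha_i,\beta_i$. One asks for a permutation $\sigma$ such that
\begin{align}\label{eq:problem}
\big\|\Diag(\alpha_i-\beta_{\sigma(i)})\big\|\leq c\,\|a-b\|
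\end{align}
in a given unitarily invariant norm. The basic results are as follows.

\begin{theorem}\label{t_known}
Inequality \eqref{eq:problem} holds for some $\sigma$
\begin{enumerate}
\item with $c=1$ in every unitarily invariant norm, if $a,b$ are self-adjoint \cite{Mi};
\item with $c=1$ in the Hilbert--Schmidt norm \cite{HW};
\item with an absolute constant $c$ in the operator norm \cite{BDM}.
\end{enumerate}
\end{theorem}

Mirsky \cite{Mi} asked whether (1) extends to normal matrices. With $c=1$ it does not, even in the operator norm \cite{Ho}. This leaves the question whether $c$ can be taken independent of $n$. It can when $a,b$ are unitary \cite{BDM} and when $a-b$ is normal \cite{Su}. For general normal matrices we know of no such bound in a Schatten norm $\|\cdot\|_p$ with $p\neq2,\infty$. Comparison with (2) gives only $c=n^{|1/2-1/p|}$.

We answer the question for all $p>1$. The answer follows from an estimate for the individual distances, in which one permutation serves all norms.

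\begin{theorem}[see Theorems \ref{t_finite}, \ref{t_inf} and Corollary \ref{c_norms}]\label{t_main}
There is an absolute constant $C$ with the following property. For normal $n\times n$ matrices $a,b$ there is a permutation $\sigma$ such that the $k$-th largest of the numbers $|\alpha_i-\beta_{\sigma(i)}|$ satisfies
\begin{align}\label{eq:main}
d_k\leq\frac Ck\sum_{j=1}^ks_j(a-b),\qquad1\leq k\leq n .
\end{align}
Moreover,
\begin{enumerate}
\item this $\sigma$ satisfies \eqref{eq:problem} with $c=Cp/(p-1)$ in the Schatten $p$-norm for $1<p<\infty$, and with $c=C$ in the operator norm;
\item it satisfies \eqref{eq:problem} with $c=C(1+\log n)$ in every unitarily invariant norm;
\item the analogue of \eqref{eq:main} holds for normal $a,b\in L_1(\calM,\tau)$ when $\calM$ is a II$_1$-factor, and for the discrete eigenvalues of normal $a,b\in B(H)$ with $a-b$ compact.
\end{enumerate}
\end{theorem}

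The case $k=1$ of \eqref{eq:main} is Theorem \ref{t_known}(3), with a worse constant. For every $k$ the right-hand side is optimal up to the factor $C$ (Proposition \ref{p_sharp}). Part (3) extends to normal operators, for $p>1$ and up to a constant, Kato's theorem on the variation of discrete spectra \cite{Ka}. Earlier extensions of that theorem are in \cite{BD}, and distances between unitary orbits in factors are studied in \cite{HN}. Our method does not settle the trace norm: we do not know whether the logarithm in (2) can be removed.

For the supremum we obtain an exact formula. Let $\calM$ be a finite factor, let $1\leq p\leq2$ and let $a,b\in L_p(\calM,\tau)$ be normal. Theorem \ref{t_der} states that
\begin{align}\label{eq:intro-der}
\|\delta_{a,b}\|_{\calM\to L_p(\calM,\tau)}=\sup_\pi\Big(\int|z-w|^p\,d\pi(z,w)\Big)^{1/p},
\end{align}
where $\pi$ runs over the couplings of the spectral distributions of $a$ and $b$. This identifies the norm that is estimated in \eqref{eq:BBS}. The case $p=2$ goes back to \cite{HW}, and the case of a Hermitian and a skew-Hermitian matrix is due to Ando and Bhatia \cite{AB}. For self-adjoint $a,b$ and general symmetric spaces, see \cite{HPSX}.

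\subsection{Structure and overview}
Section \ref{s_prelim} fixes notation. In Section \ref{s_cQ} we attach a number $c(Q)$ to each dyadic square $Q\subset\CC$ and bound the sum of these numbers over the squares of a given size. Section \ref{s_tech} contains the main step, Theorem \ref{t_tech}, in which the $c(Q)$ serve as the capacities of a network. We apply it to finite factors in Section \ref{s_finite} and to $B(H)$ in Section \ref{s_inf}. Formula \eqref{eq:intro-der} is proved in Section \ref{s_der}. The Appendix shows that \eqref{eq:main} is sharp.

Two ideas are taken from \cite{BDM}: the Fourier representation of $1/z$ away from the origin, and the reduction of a matching problem to a comparison of spectral subspaces. There they are used at a single scale. The new step is Lemma \ref{l_cut}, which treats all scales at once.

\section{Preliminaries}\label{s_prelim}
Let $\calM$ be a von Neumann algebra with a faithful normal semifinite trace $\tau$ and unitary group $\calU(\calM)$. On factors of type I we take $\tau=\Tr$. The spectral measure of a normal operator $a$ is denoted by $e_a$, and its spectrum by $\sigma(a)$.

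We write $\mu_t(x)$ for the singular value function \cite{FK}. In type I it equals $s_k(x)$ on $[k-1,k)$. For $t,\rho>0$ put
$$\calC_t(x)=\frac1t\int_0^t\mu_s(x)\,ds,\qquad N_x(\rho)=\frac1\rho\,\tau\big((|x|-\rho)_+\big).$$
Suppose $0<\calC_t(x)<\infty$. Since $\mu_s(x)\leq\calC_t(x)$ for $s\geq t$, we have $\tau((|x|-\rho)_+)\leq t\,\calC_t(x)$ whenever $\rho\geq\calC_t(x)$. Hence
\begin{align}\label{eq:N}
N_x\big(\lambda\,\calC_t(x)\big)\leq t/\lambda,\qquad\lambda\geq1 .
\end{align}
If $z=z'+z''$ and $\|z''\|\leq\varepsilon/2$, then $\mu_t(z)\leq\mu_t(z')+\varepsilon/2$. Chebyshev's inequality then gives
\begin{align}\label{eq:cheb}
\tau\big(\chi_{(\varepsilon,\infty)}(|z|)\big)\leq4\varepsilon^{-2}\|z'\|_2^2 .
\end{align}

Let $\calM$ be a finite factor and let $a,b$ be normal. We define a set $\Pi(a,b)$ of measures on $\CC^2$. In type II$_1$ it consists of all positive Borel measures with marginals $\tau\circ e_a$ and $\tau\circ e_b$. In type I$_n$ it consists of the measures $\sum_i\delta_{(\alpha_i,\beta_{\sigma(i)})}$, where $\sigma$ is a permutation. For $\pi\in\Pi(a,b)$ let
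$$d_\pi(t)=\inf\{r\geq0:\ \pi(|z-w|>r)\leq t\}$$
be the decreasing rearrangement of $|z-w|$, so that $\|d_\pi\|_p^p=\int|z-w|^p\,d\pi$.

\begin{lemma}\label{l_realize}
Let $\calM$ be a finite factor, let $1\leq p<\infty$ and let $a,b\in L_p(\calM,\tau)$ be normal. For each $\pi\in\Pi(a,b)$, the number $\|d_\pi\|_p$ lies in the closure of $\{\|a-ubu^*\|_p:\ u\in\calU(\calM)\}$.
\end{lemma}
\begin{proof}
Suppose first that the spectra are finite. Write $e_a(\{\alpha\})=\sum_\beta e_{\alpha\beta}$ and $e_b(\{\beta\})=\sum_\alpha f_{\alpha\beta}$, where $e_{\alpha\beta}$ and $f_{\alpha\beta}$ are projections of trace $\pi(\{(\alpha,\beta)\})$. There is a unitary $u$ with $uf_{\alpha\beta}u^*=e_{\alpha\beta}$ for all $\alpha,\beta$, and then $\|a-ubu^*\|_p=\|d_\pi\|_p$. In general, approximate $a,b$ in $L_p$ by $\varphi(a),\psi(b)$ with $\varphi,\psi$ simple, and replace $\pi$ by its image under $\varphi\times\psi$.
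\end{proof}

Dyadic squares in $\CC$ are half-open. The side of $Q$ is denoted by $\ell(Q)$, and $\lambda Q$ is the concentric half-open square of side $\lambda\ell(Q)$. We need the following form of the Whitney decomposition.

\begin{lemma}\label{l_whitney}
Let $S\subset\CC$ be closed and non-empty. Let $\calW(S)$ be the family of maximal dyadic squares $Q$ with $5Q\cap S=\emptyset$. Then $\calW(S)$ is a partition of $\CC\setminus S$. For each $Q\in\calW(S)$, the square $11Q$ meets $S$, and $3Q$ meets $3Q'$ for at most $500$ squares $Q'\in\calW(S)$.
\end{lemma}
\begin{proof}
The condition $5Q\cap S=\emptyset$ holds for small squares containing a given point outside $S$, and fails for large ones. This gives the partition. If $\widehat Q$ is the parent of $Q\in\calW(S)$, then $5\widehat Q$ meets $S$ and is contained in $11Q$.

Hence the $\ell_\infty$-distance from any point of $3Q$ to $S$ lies between $\ell(Q)$ and $7\ell(Q)$. If $3Q$ meets $3Q'$, it follows that $\ell(Q)/\ell(Q')\in\{\frac14,\frac12,1,2,4\}$. For each of these ratios there are at most $(3\ell(Q)/\ell(Q')+4)^2$ such squares $Q'$. The sum of these five bounds is less than $500$.
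\end{proof}

\section{The numbers $c(Q)$}\label{s_cQ}
Throughout Sections \ref{s_cQ} and \ref{s_tech}, $a,b\in\calM$ are normal and $x=a-b$. We assume that $N_x(\rho)<\infty$ for all $\rho>0$. We fix $\varepsilon=1/2000$.

\begin{definition}
For a dyadic square $Q$ put $q_Q=e_b(Q)$, $p_Q=e_a(\CC\setminus3Q)$ and
$$c(Q)=\tau\big(\chi_{(\varepsilon,\infty)}(|p_Qq_Q|)\big).$$
\end{definition}
Thus $c(Q)$ counts the directions in the spectral subspace of $b$ over $Q$ that are not almost contained in the spectral subspace of $a$ over $3Q$. In type I it is an integer.

\begin{lemma}\label{l_count}
There is an absolute constant $K_0$ such that for every $r=2^j$, $j\in\mathbb Z$,
$$\sum_{\ell(Q)=r}c(Q)\leq N_x(r/K_0).$$
\end{lemma}
\begin{proof}
For a finite complex measure $m$ on $\CC$ put $\widehat m(z)=\int e^{i\Re(\bar\theta z)}\,dm(\theta)$ and
$$T_m(y)=\int e^{i\Re(\bar\theta a)}\,y\,e^{-i\Re(\bar\theta b)}\,dm(\theta),\qquad y\in\calM .$$
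Then $\|T_m(y)\|\leq\|m\|\,\|y\|$ and $\|T_m(y)\|_1\leq\|m\|\,\|y\|_1$. If the spectra of $a$ and $b$ are finite, then
\begin{align}\label{eq:schur}
T_m(y)=\sum_{\alpha,\beta}\widehat m(\alpha-\beta)\,e_a(\{\alpha\})\,y\,e_b(\{\beta\}).
\end{align}

Fix a smooth function $h$ which equals $1$ near $0$ and has compact support in the open unit disc. The function $\phi(z)=(h(z/2)-h(z))/z$ is smooth and compactly supported, and
$$\frac{1-h(z)}{z}=\sum_{k\geq0}2^{-k}\phi(z/2^k).$$
Dilations preserve total variation. So there are an absolute constant $\kappa\geq1$ and measures $m_1,m_2$ of norm at most $\kappa$ with
$$\widehat m_1(z)=1-h(z/r),\qquad\widehat m_2(z)=\frac rz\big(1-h(z/r)\big).$$
Put $y=T_{m_1}(\mathbf 1)$, so that $\|y\|\leq\kappa$. We claim that
\begin{align}\label{eq:y}
y=r^{-1}T_{m_2}(x),\qquad p_Q\,y\,q_Q=p_Qq_Q\quad\text{if }\ell(Q)=r .
\end{align}
For finite spectra this follows from \eqref{eq:schur}, because $\dist(Q,\CC\setminus3Q)=r$. In general, approximate $a$ and $b$ in norm by simple functions of themselves, chosen so that $p_Q$ and $q_Q$ do not change. Then use dominated convergence.

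Let $\rho=\varepsilon r/(2\kappa)$. By polar decomposition, $x=x'+x''$ with $\|x''\|\leq\rho$ and $\|x'\|_1=\tau((|x|-\rho)_+)$. Put $y'=r^{-1}T_{m_2}(x')$ and $y''=r^{-1}T_{m_2}(x'')$. Then $y=y'+y''$ and $\|y''\|\leq\varepsilon/2$. In particular $\|y'\|\leq\kappa+1$, and so
$$\|y'\|_2^2\leq\|y'\|\,\|y'\|_1\leq\kappa(\kappa+1)\,r^{-1}\,\tau\big((|x|-\rho)_+\big).$$
By \eqref{eq:y} and \eqref{eq:cheb} we have $c(Q)\leq4\varepsilon^{-2}\|y'q_Q\|_2^2$. The projections $q_Q$ with $\ell(Q)=r$ are pairwise orthogonal. Therefore
$$\sum_{\ell(Q)=r}c(Q)\leq4\varepsilon^{-2}\|y'\|_2^2\leq\frac{K_0}{r}\,\tau\big((|x|-\rho)_+\big),\qquad K_0:=4\kappa(\kappa+1)\varepsilon^{-2}.$$
Since $r/K_0\leq\rho$, the right-hand side is at most $N_x(r/K_0)$.
\end{proof}

\section{Technical result}\label{s_tech}
The next theorem moves finitely many eigenvalues of $b$ to the spectrum of $a$. It allows a closed set $F$ that can absorb any amount of mass. We take $F=\emptyset$ in finite factors, and a neighbourhood of the essential spectrum in $B(H)$.

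\begin{theorem}\label{t_tech}
Let $F\subset\CC$ be closed. Assume that $A=\sigma(a)\setminus F$ is finite and that $\tau(e_a(A))<\infty$. Let $B\subset\CC\setminus F$ be finite with $\tau(e_b(B))<\infty$. Put $A_*=A\cup\{*\}$ if $F\neq\emptyset$, and $A_*=A$ otherwise. Write $d(\alpha,\beta)=|\alpha-\beta|$ and $d(*,\beta)=\dist(\beta,F)$.

Then there is a function $\pi:A_*\times B\to[0,\infty)$ such that
\begin{enumerate}[(i)]
\item $\sum_{\alpha\in A_*}\pi(\alpha,\beta)=\tau(e_b(\{\beta\}))$ for $\beta\in B$;
\item $\sum_{\beta\in B}\pi(\alpha,\beta)\leq\tau(e_a(\{\alpha\}))$ for $\alpha\in A$;
\item $\sum_{d(\alpha,\beta)>r}\pi(\alpha,\beta)\leq N_x(r/K)$ for all $r>0$, where $K=18K_0$.
\end{enumerate}
If $\calM$ is a factor of type I, then $\pi$ can be chosen integer-valued.
\end{theorem}

We first outline the proof. We let a square $Q$ carry at most $c(Q)$ units of mass, over a distance comparable to $\ell(Q)$. Any flow that respects these capacities satisfies (iii), by Lemma \ref{l_count}. The max-flow min-cut theorem reduces the existence of the flow to the following lemma.

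\begin{lemma}\label{l_cut}
Let $S\subset\CC$ be closed and non-empty, and let $\mathcal F\subset\calW(S)$ be finite. Then
$$\sum_{Q\in\mathcal F}\tau(e_b(Q))\leq\tau\big(e_a(\CC\setminus S)\big)+\sum_{Q\in\mathcal F}c(Q).$$
\end{lemma}
\begin{proof}
Let $\calM$ act on $H$. For $Q\in\mathcal F$ put $g_Q=q_Q-\chi_{(\varepsilon,\infty)}(|p_Qq_Q|)$. This is a subprojection of $q_Q$ with
$$\tau(q_Q)=\tau(g_Q)+c(Q),\qquad\|p_Qg_Q\|\leq\varepsilon .$$
The projections $g_Q$ are pairwise orthogonal. Define
$$g=\sum_{Q\in\mathcal F}g_Q,\qquad w=\sum_{Q\in\mathcal F}e_a(3Q)\,g_Q .$$
Each $3Q$ misses $S$, so $w=e_a(\CC\setminus S)\,w\,g$. We show that $w$ is injective on $gH$.

Let $\xi\in gH$, and put $\xi_Q=g_Q\xi$ and $\eta_Q=e_a(3Q)\xi_Q$. Then
$$\|\eta_Q-\xi_Q\|\leq\varepsilon\|\xi_Q\|,\qquad(1-\varepsilon^2)\|\xi_Q\|^2\leq\|\eta_Q\|^2\leq\|\xi_Q\|^2 .$$
Let $Q\neq Q'$. If $3Q$ and $3Q'$ are disjoint, then $\eta_Q\perp\eta_{Q'}$. In any case $\xi_Q\perp\xi_{Q'}$, which gives
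$$|\langle\eta_Q,\eta_{Q'}\rangle|\leq|\langle\eta_Q-\xi_Q,\eta_{Q'}\rangle|+|\langle\xi_Q,\eta_{Q'}-\xi_{Q'}\rangle|\leq\varepsilon\big(\|\xi_Q\|^2+\|\xi_{Q'}\|^2\big).$$
By Lemma \ref{l_whitney}, each $3Q$ meets at most $500$ of the squares $3Q'$. Hence
$$\|w\xi\|^2=\sum_{Q,Q'}\langle\eta_Q,\eta_{Q'}\rangle\geq(1-\varepsilon^2-1000\varepsilon)\|\xi\|^2\geq\tfrac14\|\xi\|^2 .$$
So the right support of $w$ is $g$, while its left support is at most $e_a(\CC\setminus S)$. The two supports are equivalent, and therefore $\tau(g)\leq\tau(e_a(\CC\setminus S))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t_tech}]
Let $\mathcal Q$ be the family of squares that meet $B$ and belong to $\calW(F\cup A')$ for some $A'\subset A$ with $F\cup A'\neq\emptyset$. This family is finite. We form a network with the following vertices: a source, a sink, the points of $B$, a separate copy of $A_*$, and two vertices $Q^-,Q^+$ for each $Q\in\mathcal Q$.

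The edges of finite capacity are
\begin{itemize}
\item source $\to\beta$, of capacity $\tau(e_b(\{\beta\}))$, for $\beta\in B$;
\item $Q^-\to Q^+$, of capacity $c(Q)$, for $Q\in\mathcal Q$;
\item $\alpha\to$ sink, of capacity $\tau(e_a(\{\alpha\}))$, for $\alpha\in A$.
\end{itemize}
The edges of infinite capacity are
\begin{itemize}
\item $\beta\to Q^-$ if $\beta\in Q$, and $Q^+\to\alpha$ if $\alpha\in11Q$;
\item $\beta\to\alpha$ if $\alpha=\beta$ as complex numbers;
\item $Q^+\to*$ if $11Q$ meets $F$, and $*\to$ sink.
\end{itemize}

We claim that every cut has capacity at least $\tau(e_b(B))$. Consider a cut of finite capacity. Let $B'\subset B$ be the set of points on the source side, and let $A'\subset A$ be the set of points on the sink side. Put $S=F\cup A'$. The vertex $*$, if present, lies on the sink side.

If $S=\emptyset$, then all the edges $\alpha\to$ sink are cut. Their total capacity is $\tau(\mathbf 1)\geq\tau(e_b(B))$.

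Now let $S\neq\emptyset$. No edge of infinite capacity is cut, so $B'\cap S=\emptyset$. Let $\mathcal F$ consist of the squares of $\calW(S)$ that meet $B'$. These squares cover $B'$ and belong to $\mathcal Q$. For $Q\in\mathcal F$, the vertex $Q^-$ is on the source side. The vertex $Q^+$ is on the sink side, because $11Q$ meets $S$. So the capacity of the cut is at least
$$\tau\big(e_b(B\setminus B')\big)+\sum_{Q\in\mathcal F}c(Q)+\tau\big(e_a(\CC\setminus S)\big).$$
By Lemma \ref{l_cut}, the last two terms add up to at least $\tau(e_b(B'))$. This proves the claim.

By the max-flow min-cut theorem \cite{FF}, there is a flow that saturates every edge leaving the source. It can be chosen integral when the finite capacities are integers. Decompose the flow into paths, and let $\pi(\alpha,\beta)$ be the total weight of the paths through both $\beta$ and $\alpha$. Then (i) and (ii) hold.

A path either has $d(\alpha,\beta)=0$ or uses an edge $Q^-\to Q^+$. In the second case $d(\alpha,\beta)\leq6\sqrt2\,\ell(Q)<9\ell(Q)$. Lemma \ref{l_count} now gives
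$$\sum_{d(\alpha,\beta)>r}\pi(\alpha,\beta)\leq\sum_{2^j>r/9}\frac{K_0}{2^j}\,\tau\Big(\big(|x|-\tfrac{2^j}{K_0}\big)_+\Big)\leq\frac{18K_0}{r}\,\tau\Big(\big(|x|-\tfrac{r}{9K_0}\big)_+\Big).$$
The right-hand side is at most $N_x(r/K)$, which proves (iii).
\end{proof}

\section{Estimates for normal operators in finite factors}\label{s_finite}
From now on $C=8K$.

\begin{theorem}\label{t_finite}
Let $\calM$ be a finite factor and let $a,b\in L_1(\calM,\tau)$ be normal. There is $\pi\in\Pi(a,b)$ such that
\begin{align}\label{eq:finite}
d_\pi(t)\leq\frac Ct\int_0^t\mu_s(a-b)\,ds,\qquad t>0 .
\end{align}
If $\calM$ is of type I$_n$, the corresponding permutation satisfies \eqref{eq:main}.
\end{theorem}
\begin{proof}
Put $x=a-b$. If $x=0$ we take the diagonal coupling, so assume $x\neq0$.

Suppose first that the spectra are finite. Apply Theorem \ref{t_tech} with $F=\emptyset$ and $B=\sigma(b)$. The total mass of $\pi$ is $\tau(\mathbf 1)$, so equality holds in (ii). Thus $\pi\in\Pi(a,b)$; in type I$_n$ this uses that $\pi$ is integer-valued. By (iii) and \eqref{eq:N},
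\begin{align}\label{eq:half}
\pi\big(|z-w|>2K\,\calC_t(x)\big)\leq t/2,\qquad t>0 .
\end{align}
This implies \eqref{eq:finite}. In type I$_n$, taking $t=k$ shows that fewer than $k$ distances exceed $2K\,\calC_k(x)$, which gives \eqref{eq:main}.

Now let $\calM$ be of type II$_1$ and let $a,b$ be arbitrary. Choose simple functions $\varphi_n,\psi_n$ such that $a_n=\varphi_n(a)\to a$ and $b_n=\psi_n(b)\to b$ in $L_1$. Then $\calC_t(a_n-b_n)\to\calC_t(x)$ for each $t$. Let $\pi_n\in\Pi(a_n,b_n)$ satisfy \eqref{eq:half} for $a_n-b_n$.

The marginals of $\pi_n$ converge weakly to $\tau\circ e_a$ and $\tau\circ e_b$. Hence the sequence $(\pi_n)$ is tight, and a subsequence converges weakly to some $\pi\in\Pi(a,b)$. The set $\{|z-w|>C\,\calC_t(x)\}$ is open, and its $\pi_n$-measure is at most $t/2$ for large $n$. So its $\pi$-measure is at most $t/2$, and \eqref{eq:finite} follows.
\end{proof}

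\begin{corollary}\label{c_norms}
Let $\calM$ be a finite factor, let $1<p<\infty$ and let $a,b\in L_p(\calM,\tau)$ be normal. Then
$$\frac{p-1}{Cp}\inf_{\pi\in\Pi(a,b)}\|d_\pi\|_p\leq\inf_{u\in\calU(\calM)}\|au-ub\|_p\leq\inf_{\pi\in\Pi(a,b)}\|d_\pi\|_p .$$
Moreover, parts (1) and (2) of Theorem \ref{t_main} hold.
\end{corollary}
\begin{proof}
The upper bound follows from Lemma \ref{l_realize}. For the lower bound, apply Theorem \ref{t_finite} to $a$ and $ubu^*$, noting that $\Pi(a,ubu^*)=\Pi(a,b)$. Then use Hardy's inequality, by which the averaging operator $f\mapsto t^{-1}\int_0^tf$ has norm $p/(p-1)$ on $L_p(0,\infty)$. Part (1) of Theorem \ref{t_main} follows in the same way from \eqref{eq:main}.

For part (2), consider the $n\times n$ matrix with entries $1/k$ for $j\leq k$ and $0$ for $j>k$. Its row and column sums are at most $1+\log n$. It is therefore $1+\log n$ times a doubly substochastic matrix, and such matrices contract every symmetric norm on $\CC^n$.
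\end{proof}

\begin{remark}
The same argument gives $\|d_\pi\|_E\leq C_E\|a-b\|_E$ for every symmetric function space $E$ on which the averaging operator is bounded. The coupling $\pi$ does not depend on $E$.
\end{remark}

\section{Estimates for normal operators in $B(H)$}\label{s_inf}
Let $H$ be infinite-dimensional, and let $a,b\in B(H)$ be normal with $x=a-b$ compact. Then $a$ and $b$ have the same essential spectrum $\Sigma$. Let $(\alpha_i)_{i\in I}$ and $(\beta_j)_{j\in J}$ list their eigenvalues outside $\Sigma$, with multiplicity. Only finitely many of these lie outside a given neighbourhood of $\Sigma$.

A \emph{pairing} is a bijection between a subset of $I$ and a subset of $J$. Its \emph{distances} are the numbers $|\alpha_i-\beta_j|$ for the pairs, together with the distances to $\Sigma$ of all unpaired eigenvalues. Matching each unpaired eigenvalue with a nearest point of $\Sigma$ gives extended enumerations in the sense of \cite{Ka}.

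\begin{theorem}\label{t_inf}
There is a pairing such that, for every $k\geq1$, fewer than $k$ of its distances exceed $\frac Ck\sum_{j\leq k}s_j(a-b)$. In particular, for $1<p<\infty$ the $\ell_p$-norm of its distances is at most $\frac{Cp}{p-1}\|a-b\|_p$.
\end{theorem}
\begin{proof}
We may assume $x\neq0$. Call a map $f$ from a subset of $J$ to $I\cup\{*\}$ \emph{admissible} if it takes each value in $I$ at most once. Put $D_f(j)=|\alpha_{f(j)}-\beta_j|$ if $f(j)\in I$, and $D_f(j)=\dist(\beta_j,\Sigma)$ otherwise. We first construct an admissible $f$ on all of $J$ with
\begin{align}\label{eq:onesided}
\#\{j:\ D_f(j)>r\}\leq N_x\big(r/(2K)\big),\qquad r>0 .
\end{align}

Let $B$ be a finite non-empty subset of $\sigma(b)\setminus\Sigma$. Put
$$F=\{z:\ \dist(z,\Sigma)\leq\tfrac12\dist(B,\Sigma)\}.$$
Then $\dist(\beta,\Sigma)\leq2\dist(\beta,F)$ for $\beta\in B$. The integer-valued function $\pi$ of Theorem \ref{t_tech} defines an admissible map $f_B$ on $\{j:\beta_j\in B\}$. We change $f_B(j)$ to $*$ whenever $|\alpha_{f_B(j)}-\beta_j|\geq\frac12\dist(\beta_j,\Sigma)$. Each $D_{f_B}(j)$ is then at most twice the corresponding value of $d$ in Theorem \ref{t_tech}. So $f_B$ satisfies \eqref{eq:onesided}.

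For fixed $j$, either $f_B(j)=*$ or $\dist(\alpha_{f_B(j)},\Sigma)>\frac12\dist(\beta_j,\Sigma)$. Thus $f_B(j)$ lies in a finite set that does not depend on $B$. Let $B$ increase to $\sigma(b)\setminus\Sigma$. A diagonal argument gives a pointwise limit $f$, which is admissible and satisfies \eqref{eq:onesided}. Exchanging $a$ and $b$, we obtain a map $f':I\to J\cup\{*\}$ with the same properties.

We combine $f$ and $f'$ as in the Cantor--Bernstein theorem. On $I\sqcup J$, draw an arrow from each vertex to its image, unless that image is $*$. Every vertex has at most one incoming and at most one outgoing arrow. So the components are cycles of even length and directed paths, and a last vertex of a path has image $*$.

In each component, pair consecutive vertices along alternate arrows. Start from the first vertex if there is one, and otherwise work backwards from the last vertex if there is one. A vertex remains unpaired only if it ends a finite path, in which case its image is $*$. Hence the distances of the resulting pairing form a subfamily of the numbers $D_f(j)$ and $D_{f'}(i)$.

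By \eqref{eq:onesided}, at most $2N_x(r/(2K))$ of these distances exceed $r$. For $r=8K\,\calC_k(x)$ this bound is at most $k/2$, by \eqref{eq:N}. The last assertion follows from Hardy's inequality.
\end{proof}

\section{Norms of derivations associated to normal elements}\label{s_der}
We turn to the supremum of $\|a-ubu^*\|_p$. Here rearrangements of the spectra give the exact value.

\begin{theorem}\label{t_der}
Let $\calM$ be a finite factor, let $1\leq p\leq2$ and let $a,b\in L_p(\calM,\tau)$ be normal. Then
$$\|\delta_{a,b}\|_{\calM\to L_p(\calM,\tau)}=\sup_{u\in\calU(\calM)}\|a-ubu^*\|_p=\sup_{\pi\in\Pi(a,b)}\|d_\pi\|_p .$$
\end{theorem}
\begin{proof}
The first equality follows from the Russo--Dye theorem \cite{RD}. By Lemma \ref{l_realize}, and since $\Pi(a,ubu^*)=\Pi(a,b)$, it remains to prove that $\|a-b\|_p\leq\sup_\pi\|d_\pi\|_p$.

We may assume that $a=\sum_i\alpha_ie_i$ and $b=\sum_j\beta_jf_j$ have finite spectra. Indeed, in type II$_1$ every coupling of simple functions $\varphi(a),\psi(b)$ is the image of a coupling of $a,b$. To see this, spread the mass over each rectangle $\varphi^{-1}(\alpha)\times\psi^{-1}(\beta)$ in proportion to the product of the marginals.

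Call a non-negative matrix $(\pi_{ij})$ a \emph{plan} if its row sums are $\tau(e_i)$ and its column sums are $\tau(f_j)$. Put $\lambda_{ij}=|\alpha_i-\beta_j|$. It suffices to show that
$$\|a-b\|_p^p\leq\Lambda:=\max\Big\{\sum_{i,j}\lambda_{ij}^p\pi_{ij}:\ (\pi_{ij})\text{ is a plan}\Big\}.$$
Indeed, in type I$_n$ this maximum is attained at a permutation, by Birkhoff's theorem.

The matrix $\gamma_{ij}=\|e_if_j\|_2^2$ is a plan. Since $a-b=\sum_{i,j}(\alpha_i-\beta_j)e_if_j$, we have for $y\in\calM$
\begin{align}\label{eq:dual}
|\tau(y^*(a-b))|\leq\sum_{i,j}\lambda_{ij}\,\gamma_{ij}^{1/2}\,\|e_iyf_j\|_2 .
\end{align}
For $p=2$ the Cauchy--Schwarz inequality finishes the proof. For $p=1$ choose a unitary $y$ with $\tau(y^*(a-b))=\|a-b\|_1$. Then $\eta_{ij}=\|e_iyf_j\|_2^2$ is a plan, and \eqref{eq:dual} gives $\|a-b\|_1\leq\sum\lambda_{ij}(\gamma_{ij}+\eta_{ij})/2\leq\Lambda$.

Let $1<p<2$, and put $q=p/(p-1)$ and $\theta=2/q$. Let $y=v|y|\in\calM$ be invertible with $\|y\|_q=1$. Such elements are dense in the unit sphere of $L_q$. The function $y(\zeta)=v|y|^{q\zeta/2}$ is bounded and analytic on the strip $0\leq\Re\zeta\leq1$, and $y(\theta)=y$.

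We use the three lines theorem in its integral form \cite[Lemma 4.3.2]{BL}. It provides probability measures $\nu_0,\nu_1$ on the lines $\Re\zeta=0$ and $\Re\zeta=1$, depending only on $\theta$, such that
$$\|e_iyf_j\|_2^2\leq\eta_{ij}^{1-\theta}\,\omega_{ij}^{\theta},$$
where
$$\eta_{ij}=\int\|e_iy(\zeta)f_j\|_2^2\,d\nu_0(\zeta),\qquad\omega_{ij}=\int\|e_iy(\zeta)f_j\|_2^2\,d\nu_1(\zeta).$$
For $\Re\zeta=0$ the element $y(\zeta)$ is unitary, so $(\eta_{ij})$ is a plan. For $\Re\zeta=1$ we have $\|y(\zeta)\|_2=1$, so $\sum\omega_{ij}=1$.

Note that $\theta/2=1/q$ and $p(1-\theta)/2=1-p/2$. By \eqref{eq:dual}, H\"older's inequality and the inequality between geometric and arithmetic means,
$$|\tau(y^*(a-b))|^p\leq\sum_{i,j}\lambda_{ij}^p\,\gamma_{ij}^{p/2}\,\eta_{ij}^{1-p/2}\leq\sum_{i,j}\lambda_{ij}^p\Big(\frac p2\gamma_{ij}+\Big(1-\frac p2\Big)\eta_{ij}\Big)\leq\Lambda .$$
Taking the supremum over $y$ completes the proof.
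\end{proof}

\begin{remark}
The formula fails for $p>2$. Let $a=\Diag(1,-1)$ and $b=\left(\begin{smallmatrix}0&i\\ i&0\end{smallmatrix}\right)$. Then $\|a-b\|_p=2$, whereas $\|d_\pi\|_p=2^{1/2+1/p}$ for both permutations. The same pair shows that \eqref{eq:problem} fails with $c=1$ when $p<2$.
\end{remark}

\begin{remark}
In \cite[Section 7]{BBS} the $L_1$-analogue of Stampfli's formula is shown to fail for normal elements of I$_n$-factors when $n=3$ or $n\geq5$. Theorem \ref{t_der} shows that it also fails for $n=4$. Let $a=\Diag(0,1,e^{2\pi i/3},e^{4\pi i/3})$.

A permutation that fixes the eigenvalue $0$ gives a total distance of at most $3\sqrt3$. Any other permutation gives at most $2+2\sqrt3$, and two transpositions attain this value. By convexity and symmetry, $\min_z\|a-z\mathbf 1\|_1=\|a\|_1=3$. Hence
$$\|\delta_a\|_{\calM\to L_1(\calM,\tau)}=2+2\sqrt3<6=2\min_{z\in\CC}\|a-z\mathbf 1\|_1 .$$
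\end{remark}

\appendix
\section{}
We show that the mean of the singular values in \eqref{eq:main} cannot be replaced by a smaller quantity, even for self-adjoint matrices.

\begin{proposition}\label{p_sharp}
Let $s_1\geq\dots\geq s_n\geq0$, let $1\leq k\leq n$ and let $\delta>0$. There are self-adjoint $n\times n$ matrices $a,b$ such that $s_j(a-b)=s_j$ for all $j$, and such that every permutation satisfies $d_k\geq\frac1k\sum_{j\leq k}s_j-\delta$.
\end{proposition}
\begin{proof}
Put $m=\frac1k\sum_{j\leq k}s_j$. Let $v$ be the unitary $k\times k$ Fourier matrix, and put
$$x=v\Diag(s_1,\dots,s_k)v^*\oplus\Diag(s_{k+1},\dots,s_n).$$
The first $k$ diagonal entries of $x$ equal $m$. Let $b=\Diag(R,2R,\dots,nR)$ and $a=b+x$.

As $R\to\infty$, first order perturbation theory shows that the eigenvalues of $a$ are $jR+x_{jj}+O(1/R)$. So for large $R$, at least $k$ eigenvalues of $a$ are at distance at least $m-\delta$ from $\sigma(b)$.
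\end{proof}

\end{document}
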